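\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\U}{{\mathcal U}}

\title[Dimension Subgroups of $p$-Groups]{Magnus Expansions and the\\
Dimension Subgroups of $p$-Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ and every $c\geqslant p$, an integral Magnus expansion is
used to construct a finite $p$-group of class at most $c$ whose
$p(c-p+1)$th dimension subgroup is non-trivial. Consequently the $n$th
dimension quotient can have $p$-torsion exactly when $p\leqslant n-2$, and the
dimension series of a nilpotent group can be quadratically longer than its
lower central series. The question of Gupta and Kuz'min whether dimension
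quotients are central is answered in the negative.
\end{abstract}
\maketitle

\section*{Introduction}

Finite type invariants make sense on any group $G$, and the elements which
invariants of type less than $n$ fail to detect form the dimension subgroup
$\Delta_nG$. It contains the term $\gamma_nG$ of the lower central series. For
pure braid groups the two are equal. The account of this case by Mostovoy and
Willerton \cite{MW} rests on two devices: a semi-direct product decomposition
which respects the filtrations, and the Magnus expansion $x\mapsto 1+X$, which
produces invariants without introducing denominators.

In general the two subgroups differ, and the dimension subgroup problem asks
by how much. Sjogren \cite{Sjogren} proved that $\Delta_nG/\gamma_nG$ has
finite exponent, divisible only by primes $p\leqslant n-2$. Rips \cite{Rips}
found $2$-torsion for $n=4$, and Gupta \cite{Gupta} for all $n\geqslant4$. Odd
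torsion was long believed not to exist, until Bartholdi and Mikhailov
\cite{BM} obtained $p$-torsion for every $p$ from the homotopy groups of
spheres. In their general construction $n$ is at least exponential in $p$. For
$p=3$ they bring it down to $n=7$, and they record the case $n=5$ as
undecided.

Here this gap is closed: \emph{$p$-torsion occurs in the $n$th dimension
quotient of some group if and only if $p\leqslant n-2$}. The two steps of the proof
loosely resemble the devices of \cite{MW}. A group is defined by prescribing its Magnus
expansion, and a semi-direct product then turns a chosen filtration of it into
a lower central series. The outcome is a finite $p$-group of class at most $c$
with $\Delta_{p(c-p+1)}\neq1$. No homotopy theory is needed.

The method bears on three other questions. Gupta and Kuz'min, who proved that
dimension quotients are abelian \cite{GK}, asked whether $\Delta_nG/\gamma_nG$
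is central in $G/\gamma_nG$ \cite[Problem 12.22(a)]{Kourovka}. It need not be:
every action of a finite $p$-group on a finite vector space over $\F_p$ occurs
inside a dimension quotient. Plotkin's problem, see \cite{Plotkin,MP,IMP}, asks
for a function $m(c)$ such that $\Delta_{m(c)}G=1$ for all $G$ of class $c$.
The earlier lower bounds known to the author are linear in $c$; it is shown
below that $m(c)\geqslant(\frac14-o(1))c^2$ is necessary. Lastly, Ionin,
Mikhailov and Petrov \cite{IMP} have shown that the dimension series of a Lie
ring can stay constant for arbitrarily many steps and then drop. The same is
proved here for groups.

Section~1 fixes the definitions and quotes Sjogren's theorem. The semi-direct
product is described in Section~2. Section~3, the heart of the paper,
constructs the basic group. The consequences for torsion and for the length of
the dimension series are drawn in Section~4, and centrality is treated in
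Section~5. The last section comments on the scope of the method.

Throughout, $p$ is a prime and $\Z_{(p)}$ is the ring of rational numbers with
denominator prime to $p$. Square brackets denote the group commutator in a
group and $xy-yx$ in a ring.


\section{Finite type invariants and dimension subgroups.}
This section collects the standard facts that will be used; a general
reference is \cite{MP}.

Write $JG$ for the augmentation ideal of $\Z G$ and $J^nG$ for its $n$th
power. A map from $G$ to an abelian group is an \emph{invariant of type $n$}
if its linear extension kills $J^{n+1}G$. Thus the elements on which all
invariants of type less than $n$ take the same value as on the identity are
those of
\[ \Delta_nG=G\cap(1+J^nG). \]
Homomorphisms carry $\Delta_n$ into $\Delta_n$. The inclusion
$\gamma_TG\subseteq\Delta_TG$ shows that, for a subgroup $B$ of $G$,
\begin{equation}\label{eq:deep}
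 B\subseteq\gamma_TG\quad\text{implies}\quad J^nB\subseteq J^{nT}G .
\end{equation}

If $G$ is a finite $p$-group then so is $JG/J^nG$, because $J^iG/J^{i+1}G$ is
a quotient of a tensor power of $G/\gamma_2G$. Moreover $\Delta_nG=1$ for
large $n$, because the augmentation ideal of $\F_pG$ is nilpotent.

The following theorem plays no part in the constructions. It is needed only
in Corollaries~\ref{cor:primes} and~\ref{cor:plateau}.

\begin{theorem}[Sjogren \cite{Sjogren}]\label{thm:sjogren}
Let $b_k$ be the least common multiple of $1,\dots,k$. For every group $G$ the
exponent of $\Delta_nG/\gamma_nG$ divides
$\prod_{k=1}^{n-2}b_k^{\binom{n-2}{k}}$.
\end{theorem}

In particular, for a finite $p$-group $\Delta_nG=\gamma_nG$ when
$n\leqslant p+1$, and $\Delta_{p+2}G/\gamma_{p+2}G$ has exponent dividing $p$.


\section{Filtrations and semi-direct products.}
An \emph{N-series} of $G$ is a chain of subgroups
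$G=G_1\supseteq G_2\supseteq\cdots$ with $[G_i,G_j]\subseteq G_{i+j}$. It is
shown here that a terminating N-series of a finite $p$-group is induced by the
lower central series of a larger group.

\begin{theorem}\label{thm:embed}
Let $G$ be a finite $p$-group with an N-series such that $G_{c+1}=1$, where
$c\geqslant1$. Then $G$ is a subgroup of a finite $p$-group $\Gamma$ of class
at most $c$ with $G\cap\gamma_n\Gamma=G_n$ for all $n$.
\end{theorem}

\noindent The group $\Gamma$ is made of polynomial sequences in the sense of
Lazard \cite{Lazard} and Leibman \cite{Leibman}, together with the shift. A
shrinking procedure like the one below is used by Darn\'e \cite{Darne}.

\begin{proof}
Choose a power $e$ of $p$ so large that, for $0\leqslant j<c$, the residue of
$\binom{x}{j}$ modulo $|G|$ depends only on $x$ modulo $e$. Let $H$ be the
group of all maps $\Z/e\to G$ and $H_k$ the subgroup of maps into $G_k$. Put
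$(\sigma f)(x)=f(x+1)$ and $\partial f=f^{-1}\cdot\sigma f$.

Suppose that $(K_k)$ is a $\sigma$-invariant N-series of a subgroup $K_1$ of
$H$, and set
\[ K'_k=\{f\in K_k\mid \partial f\in K_{k+1}\}. \]
This is the preimage of the fixed subgroup of $\sigma$ in $K_k/K_{k+1}$, so it
is a $\sigma$-invariant subgroup between $K_{k+1}$ and $K_k$. The commutator
pairing
\[ K_i/K_{i+1}\times K_j/K_{j+1}\longrightarrow K_{i+j}/K_{i+j+1} \]
commutes with $\sigma$ and so takes fixed pairs to fixed elements. Hence
$(K'_k)$ is again a $\sigma$-invariant N-series. Start from $(H_k)$ and
repeat this operation. As $H$ is finite and $H_{c+1}=1$, the process stops at
a series $(P_k)$ with $P_k\subseteq H_k$ and $\partial P_k\subseteq P_{k+1}$.

For $g\in G$ and $0\leqslant j<c$ let $f_{g,j}(x)=g^{\binom{x}{j}}$. Then
$\partial f_{g,0}=1$ and $\partial f_{g,j}=f_{g,j-1}$ for $j>0$. Therefore the
property
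\[ f_{g,j}\in K_k\quad\text{whenever }g\in G_{k+j} \]
passes from $(K_k)$ to $(K'_k)$. It holds for $(H_k)$, so it holds for
$(P_k)$.

Let $\Gamma=P_1\rtimes\langle\sigma\rangle$ and identify $g\in G$ with the
constant map $f_{g,0}$. The group $\Gamma/P_2$ is abelian and $\Gamma$ acts
trivially on each $P_k/P_{k+1}$. So
$\gamma_n\Gamma\subseteq P_n\subseteq H_n$ for $n\geqslant2$, which gives
$\gamma_{c+1}\Gamma=1$ and $G\cap\gamma_n\Gamma\subseteq G_n$. Conversely, if
$g\in G_n$ with $n\leqslant c$, then $f_{g,n-1}\in P_1$ and
$g=\partial^{n-1}f_{g,n-1}$. In $\Gamma$ the operator $\partial$ is a
commutator with the shift, so $g\in\gamma_n\Gamma$.
\end{proof}


\section{A group with a prescribed Magnus expansion.}
The object of this section is the following theorem, from which all of the
examples are derived.

\begin{theorem}\label{thm:key}
For every prime $p$ and every $m\geqslant1$ there exist a finite $p$-group $G$
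of class at most $p$, an abelian normal subgroup $A$ of $G$ and an element
$w\in G$ of order $p$ such that
\[ w-1\in \Z G\cdot J^pA+J^mG. \]
\end{theorem}

The proof is completed in Section~3.4. The plan is to produce elements of
order dividing some large $d$ which generate a subgroup containing a central
element $z$ of order $pd$. Auxiliary generators will force $d(z-1)$, and with
it $z^d-1$, into the ideal above. The delicate point is that $z^d$ must survive
when these generators are added and $A$ is made abelian. This is certified by
a linear form on the top degree of a Magnus algebra, an analogue of a weight
system, whose two factors are built in Sections~3.1 and~3.2.

Some ingredients have a history. Generators whose orders lie on widely
separated scales are used in \cite{Rips} and \cite{BM}, and a relation of the
form $\sum X_i=0$ is central to \cite{BM}. The Magnus expansion in which
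monomials with a repeated index are discarded is Milnor's \cite{Milnor}. The
special role of $p$th powers goes back to Cohn's counterexample to the
Birkhoff--Witt theorem \cite{Cohn}. Dimension subgroups relative to an abelian
normal subgroup were studied by Kuz'min \cite{Kuzmin}.

\subsection{A function on words}
Let $I=\{0,1,\dots,2p-2\}$.

\begin{lemma}\label{lemma:theta}
There is a function $\theta\colon I^p\to\Z$ such that:\\
$\mathrm{(a)}$ $\theta$ vanishes on words with a repeated letter, and
$\theta\equiv1\pmod p$ on all other words;\\
$\mathrm{(b)}$ the sum of $\theta$ over any one letter, the other $p-1$ being
fixed, is zero.
\end{lemma}

\begin{proof}
Put $I'=I\setminus\{0\}$. For a $(p-1)$-element subset $S$ of $I'$ with exactly
$k$ elements in $\{1,\dots,p-1\}$ set
\[ h(S)=(-1)^{k+1}\,k!\,(p-1-k)!. \]
By Wilson's theorem $h(S)\equiv1\pmod p$. If $D\subset I'$ has $p-2$ elements,
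then
\begin{equation}\label{eq:h}
 \sum_{j\in I'\setminus D}h(D\cup\{j\})=0 .
\end{equation}
Indeed, if $k$ elements of $D$ lie in $\{1,\dots,p-1\}$, the sum is
\[ (p-1-k)(-1)^{k}(k+1)!\,(p-2-k)!+(k+1)(-1)^{k+1}k!\,(p-1-k)!. \]
On words with distinct letters define
\[ \theta(i_1,\dots,i_p)=\begin{cases}
 h(\{i_2,\dots,i_p\}) & \text{if no letter is }0,\\
 (1-p)\,h(\{i_2,\dots,i_p\}) & \text{if }i_1=0,\\
 h(\{i_1,\dots,i_p\}\setminus\{0\}) & \text{if }0\in\{i_2,\dots,i_p\},
\end{cases}\]
and let $\theta$ be zero on all other words. Then (a) holds.

In (b) the fixed letters may be assumed distinct. If one of them is $0$, the
sum is a multiple of (\ref{eq:h}), with $D$ the set of the others. Suppose
that none is $0$. If the first letter varies, there are $p-1$ terms equal to
$h(\{i_2,\dots,i_p\})$, and the term $i_1=0$ cancels them. If another letter
varies, let $D$ be the set of fixed letters other than $i_1$. The sum is again
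(\ref{eq:h}), the term $j=i_1$ being supplied by the letter $0$.
\end{proof}

\subsection{The auxiliary generators}
It may be assumed that $m>p$. Let $q>1$ be a power of $p$ such that the series
\begin{equation}\label{eq:series}
 q\,\frac{\log(1+t)}{t}\qquad\text{and}\qquad q\,\frac{t}{\log(1+t)}
\end{equation}
have coefficients in $\Z_{(p)}$ in all degrees less than $m$. In particular
$q/j\in\Z_{(p)}$ for $1\leqslant j\leqslant m$. The integers $1,\dots,r$, where
$r=p(2p-1)$, will be called \emph{levels}. They are divided into the blocks
$E_i=\{ip+1,\dots,ip+p\}$, $i\in I$. Define powers of $p$ by
\[ q_0=q,\quad q_s=q_{s-1}^{2p^2},\quad \alpha=q_r^{\,p},\quad
   d=\alpha^pq^{2p+1},\quad d_s=d/q_s^{p+1}\qquad(1\leqslant s\leqslant r). \]
Each $d_s$ is an integer divisible by $p$.

For $i\in I$ let $L_i$ be the free abelian group with basis $X_i$ and
$Y_{i,s}$, $1\leqslant s\leqslant ip+p$; the element $Y_{i,s}$ is said to have
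level $s$. Let $R_i\subseteq pL_i$ be the subgroup spanned by $dX_i$ and the
elements $d_sY_{i,s}$. For $s\in E_i$ put
\begin{equation}\label{eq:a}
 a_s=\alpha X_i+\sum_{l\leqslant ip}\frac{\alpha}{q_l}\,Y_{i,l}
      +\frac{\alpha}{q_s^{\,p}}\,Y_{i,s}\ \in L_i .
\end{equation}

\begin{lemma}\label{lemma:tau}
There are multilinear forms $\tau_S\colon\prod_{i\in S}L_i\to\Z$, one for each
$S\subseteq I$, with $\tau_\emptyset=1$ and such that:\\
$\mathrm{(a)}$ substituting $X_j$ for the argument from $L_j$ turns $\tau_S$
into $\tau_{S\setminus\{j\}}$;\\
$\mathrm{(b)}$ $\tau_S$ vanishes if two of its arguments are among the
$a_s$;\\
$\mathrm{(c)}$ on a tuple of basis elements, one of which has level $s$, the
value of $\tau_S$ is divisible by $q_s^{p+1}$;\\
$\mathrm{(d)}$ the value of $\tau_S$ is divisible by $d$ if one of its
arguments lies in some $R_j$.
\end{lemma}

\begin{proof}
Define linear forms on $L_i$ as follows. Let $x_i$ be the coefficient of $X_i$.
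Let $u_{i,s}$ be the coefficient of $Y_{i,s}$, multiplied by $q_s^{\,p}$ if
$s\in E_i$ and by $q_s$ if $s\leqslant ip$. Let
$y_i=x_i-\sum_{s\in E_i}u_{i,s}$. By (\ref{eq:a}),
\begin{equation}\label{eq:vanish}
 y_i\ \text{ and }\ x_i-u_{i,l}\ \ (l\leqslant ip)\quad
 \text{vanish on }a_s\text{ for all }s\in E_i .
\end{equation}
If $S$ has least element $i$ and $S'=S\setminus\{i\}$, put
\[ \tau_S=y_i\,\tau_{S'}+\sum_{s\in E_i}u_{i,s}\prod_{j\in S'}(x_j-u_{j,s}). \]
Note that $s\leqslant jp$ in each factor of the product. The properties are
checked by induction on the size of $S$.

For (a), substituting $X_i$ leaves $\tau_{S'}$, and substituting $X_j$ with
$j\in S'$ gives the defining formula for $\tau_{S\setminus\{j\}}$.

For (b), at least one of the two arguments has its index in $S'$, so all the
products vanish by (\ref{eq:vanish}). If the other has index $i$ then $y_i$
vanishes, and otherwise $\tau_{S'}$ does.

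For (c), observe first that $\tau_S$ involves only those $u_{j,l}$ with
$l\in\bigcup_{k\in S}E_k$. So it vanishes on any tuple of basis elements
containing one of level at most $ip$. If the argument from $L_i$ is $X_i$,
use (a) and induction. There remains the case where it is $Y_{i,s}$ with
$s\in E_i$, and then the value is that of
\[ q_s^{\,p}\prod_{j\in S'}(x_j-u_{j,s})-q_s^{\,p}\,\tau_{S'} \]
on the other arguments. If these are all of the form $X_j$, it is zero by (a).
Suppose they are not, and let $l$ be the highest level in the whole tuple. The
first term vanishes unless every level present equals $s$, in which case it is
divisible by $q_s^{p+1}=q_l^{p+1}$. The second vanishes unless all the levels
of the other arguments exceed $s$, in which case it is divisible by
$q_l^{p+1}$ by induction. As $q_k$ divides $q_l$ for $k\leqslant l$, this
proves (c).

Part (d) follows from (c), since $d_sq_s^{p+1}=d$.
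\end{proof}

\subsection{The group}
A \emph{monomial} will mean a product of elements each of which lies in one of
the $L_i$. Let $\A=\A_0\oplus\dots\oplus\A_p$ be the graded ring obtained from
the tensor algebra of $\bigoplus_iL_i$, with coefficients reduced modulo $pd$,
by factoring out the ideal generated by
\begin{itemize}
\item the element $\sum_{i\in I}X_i$;
\item the monomials of degree greater than $p$;
\item the monomials with two factors from the same $L_i$;
\item the monomials with two factors among the $a_s$.
\end{itemize}
For $v_k\in L_{i_k}$, with $i_1,\dots,i_p$ distinct, set
\[ \Phi(v_1\cdots v_p)=\theta(i_1,\dots,i_p)\,
   \tau_{\{i_1,\dots,i_p\}}(v_1,\dots,v_p), \]
where each $v_k$ is put in the place belonging to $L_{i_k}$. Thus only the
first factor depends on the order of the $v_k$. Set $\Phi=0$ on monomials with
a repeated index. By Lemma~\ref{lemma:theta}(b) and Lemma~\ref{lemma:tau}(a),
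$\Phi$ kills the multiples of $\sum X_i$, and by Lemma~\ref{lemma:tau}(b) it
kills the last family of relations. So it is a well-defined linear map
\[ \Phi\colon\A_p\to\Z/pd . \]
Extend it by zero on the components of lower degree.

Let $\widetilde G$ be the group of units of $\A$ generated by the elements
$1+v$, with $v\in L_i$ and $i\in I$. It is a finite $p$-group of class at most
$p$, and $v\mapsto1+v$ is a homomorphism on each $L_i$. Let $N$ be the normal
closure in $\widetilde G$ of all the subgroups $1+R_i$, and let $K$ be the
subgroup generated by the elements $1+X_i$.

\begin{lemma}\label{lemma:z}
$\mathrm{(a)}$ The form $\Phi$ vanishes on $N$.\\
$\mathrm{(b)}$ There exists $z\in K\cap(1+\A_p)$ with $\Phi(z)\equiv1\pmod p$.
\end{lemma}

\begin{proof}
(a) Let $\mathfrak r\subseteq\A$ be the additive span of the iterated brackets
$[\dots[\rho,v_1],\dots,v_k]$, $k\geqslant0$, where $\rho$ lies in some $R_i$
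and each $v_j$ in some $L_{i_j}$. For $v\in L_j$ and $y\in\A$ one has $vyv=0$,
so
\[ (1+v)\,y\,(1+v)^{-1}=y+[v,y]. \]
Hence every element of $N$ is a product of elements of $1+\mathfrak r$. It is
therefore the sum of $1$, an element of $\mathfrak r$, and monomials with at
least two factors in $\bigcup_iR_i$.

On a monomial of the last kind $\Phi$ vanishes: one of the two factors is
divisible by $p$, and the other contributes $d$ by Lemma~\ref{lemma:tau}(d).
Now take a bracket of degree $p$ from the spanning set of $\mathfrak r$; its
entries may be assumed to have distinct indices. It is a signed sum of
rearrangements of one monomial, and the signs add up to zero. Its image under
$\Phi$ is thus a signed sum of values of $\theta$, which is divisible by $p$ by
Lemma~\ref{lemma:theta}(a), times a value of $\tau$, which is divisible by $d$.

(b) In $\A/\A_p$ the exponential, the logarithm and the Campbell--Hausdorff
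formula are available, since in degrees less than $p$ their denominators are
prime to $p$. Also $1+X_i=\exp X_i$. So, modulo $\A_p$, every $y\in K$ is the
exponential of a Lie polynomial in the $X_i$. If $y-1$ begins in degree $j$,
where $2\leqslant j<p$, its leading term is consequently an integer
combination of brackets of length $j$ in the $X_i$. It can be cancelled by
multiplying $y$ by a product of the corresponding group commutators and their
inverses.

The element $y=(1+X_0)(1+X_1)\cdots(1+X_{2p-2})$ has no term of degree one.
Cancelling its terms of degree $2,\dots,p-1$ in turn gives
$z\in y\,[K,K]$ with $z-1\in\A_p$.

To evaluate $\Phi(z)$, let $\C$ be the quotient of the commutative ring
$\F_p[\xi_i\mid i\in I]$ by the squares $\xi_i^2$, the sum $\sum\xi_i$ and all
terms of degree greater than $p$. There is a ring homomorphism
$\pi\colon\A\to\C$ with $\pi(X_i)=\xi_i$ and $\pi(Y_{i,s})=0$; note that it
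kills each $a_s$. Let $\varphi\colon\C\to\F_p$ be $1$ on every square-free
monomial of degree $p$ and $0$ in lower degrees. This is well defined because
a $(p-1)$-element subset of $I$ has a complement with exactly $p$ elements. By
Lemma~\ref{lemma:theta}(a) and Lemma~\ref{lemma:tau}(a),(c), the reduction of
$\Phi$ modulo $p$ is $\varphi\circ\pi$. Since $\C$ is commutative,
$\pi(z)=\pi(y)=\prod_i(1+\xi_i)$, and so
\[ \Phi(z)\equiv\binom{2p-1}{p}\equiv1\pmod p. \qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}
Put $G=\widetilde G/N$ and let $w$ be the image of $z^d=1+d(z-1)$. By
Lemma~\ref{lemma:z}, $\Phi(z^d)=d\neq0$ in $\Z/pd$, so $w\neq1$; and $w^p=1$.
The ideal $\mathfrak a$ of $\A$ generated by $\A_p$ and the $a_s$ has square
zero. Hence $\widetilde G\cap(1+\mathfrak a)$ is an abelian normal subgroup of
$\widetilde G$. Let $A$ be its image in $G$. Write $g(v)$ for the image in $G$
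of $1+v$, and keep the names $z$ and $K$ for their images. Then $A$ contains
$z$ and all the $g(a_s)$.

The ring $\A$ is not used again. The remaining calculations take place in
\[ \U=\Z_{(p)}\otimes\bigl(\Z G/(\Z G\cdot J^pA+J^mG)\bigr); \]
the ideal here is two-sided because $A$ is normal. As $JG/J^mG$ is a
$p$-group, it suffices to prove that $w=1$ in $\U$. The auxiliary generators
were chosen for the sake of the next lemma.

\begin{lemma}\label{lemma:power}
For each $i\in I$ one has $(d/q)\,(g(X_i)-1)^p=0$ in $\U$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:power}]
For $v\in L_i$ put
\[ \lambda(v)=\sum_{j=1}^{m-1}(-1)^{j-1}\frac qj\,(g(v)-1)^j\ \in\U . \]
These elements commute with one another. The map $\lambda$ is additive, since
the identity $q\log((1+t)(1+t'))=q\log(1+t)+q\log(1+t')$ holds modulo degree
$m$ over $\Q$, and hence over $\Z_{(p)}$. It kills $R_i$, so
$d_s\lambda(Y_{i,s})=0$.

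Each $\lambda(a_s)$ comes from $\Z_{(p)}\otimes JA$, and $E_i$ has $p$
elements. Thus
\[ \prod_{s\in E_i}\lambda(a_s)=0 . \]
Expand this product by means of (\ref{eq:a}). One term is
$\alpha^p\lambda(X_i)^p$. In any other term let $l$ be the highest level
present, and write the coefficient as $\alpha^p/\beta$, where $\beta$ is the
product of the denominators in (\ref{eq:a}). If $l\leqslant ip$, each of the
$p$ denominators divides $q_l$. If $l\in E_i$, then $Y_{i,l}$ occurs just
once, with denominator $q_l^{\,p}$, and the other $p-1$ denominators divide
$q_{l-1}^{\,p}$. In both cases $\beta$ divides $q_l^{\,p}q_{l-1}^{p(p-1)}$.
Since $p(p-1)+2p+1\leqslant2p^2$, it follows that $\beta q^{2p+1}$ divides
$q_l^{p+1}$. This says that $d_l$ divides $\alpha^p/\beta$, so the term is
zero.

Hence $\alpha^p\lambda(X_i)^p=0$. Put $t=g(X_i)-1$. The product of
$\lambda(X_i)$ with the second series in (\ref{eq:series}), truncated below
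degree $m$, is $q^2t$. Therefore $\alpha^pq^{2p}t^p=0$, and
$\alpha^pq^{2p}=d/q$.
\end{proof}

With $t=g(X_i)-1$ as before, the relation $g(X_i)^d=1$ reads
\[ \sum_{j=1}^{m-1}\binom dj t^j=0 . \]
The number $\binom dj=\frac dj\binom{d-1}{j-1}$ is divisible in $\Z_{(p)}$ by
$d/q$ for all $j<m$, and by $d$ for $j<p$. So Lemma~\ref{lemma:power} removes
the terms with $j\geqslant p$, and what is left is $dt$ times a unit. Thus
$d(g(X_i)-1)=0$ for every $i$. The identity $xy-1=(x-1)y+(y-1)$ extends this
to all of $K$; in particular $d(z-1)=0$. Finally $(z-1)^p=0$, as $z\in A$, and
so
\[ w-1=z^d-1=\sum_{j=1}^{p-1}\binom dj(z-1)^j=0 . \]
This proves Theorem~\ref{thm:key}. \qed


\section{The dimension series of a finite {\em p}-group.}
The two constructions are now combined, by placing the abelian subgroup of
Theorem~\ref{thm:key} deep in a lower central series.

\begin{theorem}\label{thm:main}
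For every prime $p$ and every $c\geqslant p$ there is a finite $p$-group
$\Gamma$ with
\[ \gamma_{c+1}\Gamma=1\qquad\text{and}\qquad\Delta_{p(c-p+1)}\Gamma\neq1 . \]
\end{theorem}

\begin{proof}
Put $T=c-p+1$ and take $G$, $A$ and $w$ from Theorem~\ref{thm:key} with
$m=pT$. Let $A_j=A$ for $j\leqslant0$ and $A_{j+1}=[A_j,G]$ for $j\geqslant0$.
By the three subgroups lemma $[A_j,\gamma_iG]\subseteq A_{i+j}$. As $A$ is
abelian, the normal subgroups
\[ G_n=\gamma_nG\cdot A_{n-T} \]
form an N-series. It has $A\subseteq G_T$ and
$G_{c+1}=\gamma_{c+1}G\cdot A_p\subseteq\gamma_{p+1}G=1$.

Theorem~\ref{thm:embed} embeds $G$ in a finite $p$-group $\Gamma$ of class at
most $c$ with $A\subseteq\gamma_T\Gamma$. Then $J^pA\subseteq J^{pT}\Gamma$ by
(\ref{eq:deep}), and also $J^mG\subseteq J^{pT}\Gamma$. So
$w\in\Delta_{pT}\Gamma$.
\end{proof}

\subsection{The primes in a dimension quotient}
The restriction on primes in Sjogren's theorem turns out to be exact in every
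degree.

\begin{corollary}\label{cor:primes}
For a prime $p$ and an integer $n\geqslant1$ the following are equivalent:\\
$\mathrm{(a)}$ $\Delta_nG/\gamma_nG$ has an element of order $p$ for some group
$G$;\\
$\mathrm{(b)}$ $\Delta_nG\neq\gamma_nG$ for some finite $p$-group $G$;\\
$\mathrm{(c)}$ $n\geqslant p+2$.
\end{corollary}

\begin{proof}
Clearly (b) implies (a), and (a) implies (c) by Theorem~\ref{thm:sjogren}. If
$n\geqslant p+2$, then $p(n-p)-n=(p-1)n-p^2\geqslant p-2\geqslant0$. So the
group of Theorem~\ref{thm:main} with $c=n-1$ has $\gamma_n\Gamma=1$ and
$\Delta_n\Gamma\neq1$.
\end{proof}

For example, Tahara \cite{Tahara} proved that the exponent of
$\Delta_5G/\gamma_5G$ always divides $6$. The product of the groups just
obtained for $p=2$ and $p=3$ shows that $6$ is attained.

\subsection{The length of the series}
For a fixed class the prime can be chosen freely, and the best choice is near
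$c/2$. Some of the resulting values are listed in Table~\ref{table}.

\begin{corollary}\label{cor:quadratic}
For every $c\geqslant2$ there is a finite nilpotent group $\Gamma$ of class at
most $c$ such that $\Delta_n\Gamma\neq1$ for some
$n\geqslant\frac29(c+1)^2$. As $c\to\infty$ one can take
$n=(\frac14-o(1))c^2$. In particular there is no integer $C$ such that
$\Delta_{Cn}G\subseteq\gamma_nG$ for all $G$ and $n$.
\end{corollary}

\begin{proof}
By Bertrand's postulate there is a prime with
$\frac13(c+1)<p\leqslant\frac23(c+1)$, and then
$p(c+1-p)\geqslant\frac29(c+1)^2$. By the prime number theorem there is a prime
$p=(\frac12+o(1))c$. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{table}
\begin{center}
\begin{tabular}{|l||r|r|r|r|r|r|r|r|r|r|r|}
\hline
$c$ &3&4&5&6&7&8&9&10&20&50&100\\ \hline
$p$ &2&3&3&3&5&5&5&5&11&23&53\\
$n$ &4&6&9&12&15&20&25&30&110&644&2544\\
\hline
\end{tabular}
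\end{center}
\caption{Values of $n$ for which Theorem~\ref{thm:main} gives a $p$-group of
class at most $c$ with $\Delta_n\neq1$.}
\label{table}
\end{table}

\subsection{Repeated terms}
Once two consecutive terms of a lower central series agree, all later terms
agree with them. The dimension series of a group has no such property, however
many terms coincide.

\begin{corollary}\label{cor:plateau}
For every odd prime $p$ there is a finite $p$-group $\Gamma$ with
\[ \Delta_{p+2}\Gamma=\Delta_{p+3}\Gamma=\dots=\Delta_{2p}\Gamma\neq1, \]
while $\Delta_n\Gamma=1$ for large $n$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} there are finite $p$-groups of class at most $p+1$
with $\Delta_{2p}\neq1$. Let $\Gamma$ be one of least order, and let
$1\neq w\in\Delta_{2p}\Gamma$. By minimality every non-trivial normal subgroup
contains $w$, so the centre of $\Gamma$ is cyclic. By
Theorem~\ref{thm:sjogren}, the subgroup $\Delta_{p+2}\Gamma$ has exponent $p$
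and lies in $\Delta_{p+1}\Gamma=\gamma_{p+1}\Gamma$, which is central. So it
has order $p$ and equals $\Delta_{2p}\Gamma$. The last assertion holds for all
finite $p$-groups.
\end{proof}


\section{Dimension quotients as modules.}
This section answers the question of Gupta and Kuz'min. The idea is to
multiply all degrees in one example by a large number. This widens the gap
between the two series until a group permuting several copies of the example
fits inside it.

\begin{theorem}\label{thm:module}
Let $Q$ be a finite $p$-group and $M$ a finite $\F_pQ$-module. There exist an
integer $n$ and a finite $p$-group $\Gamma$ containing $M\rtimes Q$ such that
$\gamma_n\Gamma=1$ and $M\subseteq\Delta_n\Gamma$.
\end{theorem}

\begin{proof}
The module $M$ embeds in a free module $(\F_pQ)^k$, as one sees by dualising a
surjection from a free module onto the dual of $M$. By
Theorem~\ref{thm:main} with $c=p+1$, there is a finite $p$-group $G$ of class
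at most $c$ with an element $w\in\Delta_{c+1}G$ of order $p$.

Let $B$ be the direct product of copies of $G$ indexed by
$Q\times\{1,\dots,k\}$, and let $H=B\rtimes Q$, where $Q$ permutes the factors
by left translation. The copies of $w$ generate a subgroup of $\Delta_{c+1}B$
which is isomorphic to $(\F_pQ)^k$ as a $Q$-module. So $H$ contains
$M\rtimes Q$, with $M\subseteq\Delta_{c+1}B$.

Choose $T$ greater than the class of the finite $p$-group $H$, and put
$n=(c+1)T$. Let $B_0=H$ and $B_i=\gamma_iB$ for $i\geqslant1$. These subgroups
are normal in $H$ and satisfy $[B_i,B_{i'}]\subseteq B_{i+i'}$. Hence
\[ H_l=\prod_{\substack{i\geqslant0,\ j\geqslant1\\ iT+j\geqslant l}}
        (B_i\cap\gamma_jH) \]
defines an N-series of $H$, and $B\subseteq H_T$. A non-trivial factor has
$i\leqslant c$ and $j<T$, so $H_n=1$. Theorem~\ref{thm:embed} embeds $H$ in a
finite $p$-group $\Gamma$ with $\gamma_n\Gamma=1$ and
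$B\subseteq\gamma_T\Gamma$. By (\ref{eq:deep}),
$\Delta_{c+1}B\subseteq\Delta_n\Gamma$.
\end{proof}

\begin{corollary}\label{cor:central}
For every prime $p$ and every $k\geqslant1$ there exist a finite $p$-group
$\Gamma$ and an integer $n$ such that $\Delta_n\Gamma/\gamma_n\Gamma$ is not
contained in the $k$th term of the upper central series of
$\Gamma/\gamma_n\Gamma$. In particular
$[\Delta_n\Gamma,\Gamma]\not\subseteq\gamma_n\Gamma$.
\end{corollary}

\begin{proof}
Take $Q=\langle y\rangle$ cyclic of order greater than $k$ and $M=\F_pQ$. Then
$(y-1)^kM\neq0$, so some $k$-fold commutator of an element of $M$ with $y$ is
non-trivial.
\end{proof}


\section{Final Remarks.}
Three comments on the reach of these results follow.

\subsection{Prime powers}
Corollary~\ref{cor:primes} determines which primes divide the least common
exponent of the $n$th dimension quotients. It does not determine their
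multiplicities, as the construction produces only an element of order $p$.
That every prime power occurs for some $n$ is the theorem of \cite{BM}. The
first degree in which an element of order $p^2$ appears is not found here, nor
is any upper bound for the length of the dimension series proved.

\subsection{Groups and Lie rings}
Corollary~\ref{cor:central} has no counterpart for Lie rings. If an element of
a Lie ring $L$ lies in the $n$th power of the augmentation ideal of the
enveloping algebra, then its adjoint action maps $L$ into $\gamma_{n+1}L$; so
the dimension quotients of $L$ are central. The step in
Theorem~\ref{thm:module} which is particular to groups is the nilpotent action
of $Q$ by permutations of direct factors.

\subsection{String links and homology cylinders}
Massuyeau \cite{Massuyeau} has shown that the Goussarov--Habiro conjecture on
finite type invariants is the dimension subgroup problem for certain specific
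N-series. The examples above do not decide that conjecture. They do limit what
can be deduced from the N-series axioms alone: for every $n$ there is a
filtered group in which detecting an element outside the $n$th term requires
invariants of type $(\frac14-o(1))n^2$.

\end{document}
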